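\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\ps}{\mathscr P}
\newcommand{\ds}{\mathscr D}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{A sharp threshold in the isomorphism problem for $q$-Gaussian algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $q$-Gaussian algebras with a large finite number $N$ of generators, and with $|q|$ bounded away from $1$, undergo a transition at $q^2N=27/4$. Below this value they are isomorphic to the semicircular algebras. Above it the von Neumann algebra is not a free group factor. We also show that a mixed $q$-Gaussian algebra with finitely or infinitely many generators is isomorphic to the semicircular algebra whenever $\sum_{j\le i}q_{ij}^2<1$ for every $i$. The constant $1$ is optimal.
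\end{abstract}
\maketitle

\section{Introduction}

A free semicircular system with $N$ elements generates the free group factor $L(\FF_N)$. Bo\.zejko and Speicher \cite{BS91,BS94} deformed this system by constructing Fock representations of the relations
\[
l_i^*l_j-q_{ij}l_jl_i^*=\delta_{ij}.
\]
Here the \emph{structure array} $Q=(q_{ij})$ is real and symmetric of size $N\le\infty$, and we always assume $q_\infty:=\sup|q_{ij}|<1$. The variables $X_i=l_i+l_i^*$ generate a unital $C^*$-algebra $\A_Q$ and a von Neumann algebra $\Gamma_Q$, on which the vacuum state $\tau$ is a faithful trace. When $q_{ij}\equiv q$ we write $\A_q(\R^N)$ and $\Gamma_q(\R^N)$. These algebras share many structural properties with the free ones, which leads to the following problem; see \cite[Question 1.1]{NZ18}.

\begin{question}
For which $Q$ is $\Gamma_Q$ a free group factor?
\end{question}

The known positive answers are perturbative. For $N<\infty$, Guionnet and Shlyakhtenko \cite{GS14} combined free monotone transport with estimates of Dabrowski \cite{Dab} to prove $\Gamma_q(\R^N)\cong L(\FF_N)$ when $|q|$ is small in terms of $N$. This was extended to other deformations in \cite{NZ16,Yan}. For $N=\infty$, Nelson and Zeng \cite[Theorem 1.4]{NZ18} obtained the isomorphism for arrays whose entries are small and decay rapidly.

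The known negative answers need infinitely many generators. For $q\ne0$ and $N=\infty$, the $C^*$-algebra \cite{BCKW} and the von Neumann algebra \cite{Cas} differ from the free ones, and Ding and Yang \cite{DY} have shown that the von Neumann algebra determines $q$. For finite $N$, conjugate variables exist for every $q$ \cite{MS}, but the isomorphism problem beyond small $|q|$ is recorded as open in \cite{AJW,DY}. The free algebras themselves do not depend on $N\ge2$, by \cite{OAI,Sh26}; we do not use this.

Our first result replaces the hypotheses of Nelson and Zeng by a condition with an optimal constant.

\begin{theorem}\label{mixed}
Let $N\le\infty$ and suppose that
\begin{equation}\label{rows}
\sum_{j\le i}q_{ij}^2<1\qquad\text{for every }i.
\end{equation}
Then there is a free semicircular system $(S_i)$ in $\A_Q$ with $C^*(1,S_1,\dots,S_n)=C^*(1,X_1,\dots,X_n)$ for every $n$. In particular, $\A_Q\cong\A_0$ and $\Gamma_Q\cong L(\FF_N)$. The last conclusion fails for $N=\infty$ if the constant $1$ in \eqref{rows} is replaced by any larger number.
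\end{theorem}

The hypotheses of \cite[Theorem 1.4]{NZ18} imply \eqref{rows}; see \cite[Remark 5.4]{NZ18}. For their example $q_{ij}=q^{i+j-1}$, the sums in \eqref{rows} are at most $1/(4-4q^2)$, so the admissible range grows from $|q|<0.0002488$ to $|q|<\sqrt3/2$. Decay is not needed at all: one may take $q_{i,i+1}=q_{i+1,i}=q$ for any $|q|<1$, with the other entries zero. For constant arrays, Theorem \ref{mixed} gives the isomorphism whenever $q^2N<1$. Our main result locates the true threshold for these arrays as $N\to\infty$.

\begin{theorem}\label{main}
Let $\varepsilon>0$ and $0<\rho<1$. There is $N_0$ such that the following hold for $N_0\le N<\infty$ and $|q|\le\rho$.
\begin{enumerate}
\item[(i)] If $q^2N\le\frac{27}4-\varepsilon$, then $\A_q(\R^N)\cong\A_0(\R^N)$ and $\Gamma_q(\R^N)\cong L(\FF_N)$.
\item[(ii)] If $q^2N\ge\frac{27}4+\varepsilon$, then $\A_q(\R^N)\not\cong\A_0(\R^N)$, and $\Gamma_q(\R^N)\not\cong L(\FF_r)$ for all $r\in\{2,3,\dots,\infty\}$.
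\end{enumerate}
\end{theorem}

In particular, for every fixed $q\neq0$, the factor $\Gamma_q(\R^N)$ is not a free group factor once $N$ is large. We do not decide the critical window, the regime $|q|\to1$ with $N$ fixed, or the case $q^2N\ge1$ for small $N$.

We now describe the proofs and what they take from earlier work. The isomorphisms come from integrating a vector field along a path of laws, as is done for convex potentials in \cite{DGS,JLS}. In place of power series estimates we use an energy estimate on the Fock space. The field then only needs exponential decay in $L^2$, and we make no claim that the resulting transport is monotone. The inputs are Bo\.zejko's inequalities \cite{Boz,Nou} and the formulas of Miyagawa--Speicher and Yang \cite{MS,Yan} for the free difference quotients. Condition \eqref{rows} is a triangular form of the Hilbert--Schmidt condition of \cite{Sh04,Dab,NZ18}.

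For the non-isomorphism we start from the approximate relation $\frac1N\sum_jX_jX_iX_j\approx qX_i$, an averaging which goes back to \cite{BKS}. We correct $X$ to a tuple $Y$ which satisfies cubic relations exactly, and for which these relations leave only inner derivations into the coarse bimodule. For group algebras, such vanishing is known to obstruct freeness by entropy methods \cite{Sh21}. Here we use Popa's malleable deformation and a variant of his transversality argument \cite{Pop07,Pop08}. The number $27/4$ is the growth rate of ternary trees. Above the threshold, $Y$ is essentially a convergent sum over these trees. Below it, averaging over the same trees produces the vector field.

Section 2 collects estimates on the Fock space, and Section 3 constructs transport along a path of arrays. Theorem \ref{mixed} is proved in Section 4, and the two parts of Theorem \ref{main} in Sections 5 and 6.

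\section{Preliminaries}

\subsection{The Fock space}

Let $\F=\bigoplus_n\F_n=L^2(\Gamma_Q,\tau)$ be the Fock space, $P_n$ the projection onto $\F_n$, and $\ps$ the algebra of polynomials in the $X_i$. We write $\circ$ for concatenation of words in the letters $e_i$. A word is identified with its Wick polynomial, which is determined by
\begin{equation}\label{wick}
e_j\circ w=X_jw-l_j^*w .
\end{equation}
Juxtaposition always means the product in $\Gamma_Q$. A word $w$ has length $|w|$ and letters $w(1),w(2),\dots$, and $w^*$ is the reversed word. For two words put $q(u,w)=\prod_{r,s}q_{u(r)w(s)}$. We also write $(a\otimes b)\#x=axb$ and $\diamond(a\otimes b)=b\otimes a$. The letter $K$ denotes constants which may change from line to line.

The adjoint of concatenation is the coassociative map $\Delta w=\sum w_1\otimes w_2$. It distributes the letters of $w$ into two subwords in all possible ways, with a factor $q_{ij}$ for each pair of letters $e_i,e_j$ whose order is reversed. Its iterate is written $\sum w_1\otimes w_2\otimes w_3$. With constants depending only on an upper bound for $q_\infty$, the concatenation map $\F_m\otimes\F_n\to\F_{m+n}$ has the following properties.
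\begin{enumerate}
\item[(F1)] Its norm is at most $K$.
\item[(F2)] If $m=1$ or $n=1$, its inverse has norm at most $K$.
\item[(F3)] If $m=1$ or $n=1$, it is isometric up to a factor $1+O(q_\infty)$.
\end{enumerate}
For (F1) and (F2) see \cite{Boz,Nou}. For (F3), note that the matrix $(l_i^*l_j)$ equals $1+(q_{ij}l_jl_i^*)$, and two applications of (F1) give $\sum_i\|\sum_jq_{ij}l_jl_i^*x_j\|_2^2\le Kq_\infty^2\sum_j\|x_j\|_2^2$.

Adjoining letters whose rows in $Q$ vanish amounts to adjoining semicircular variables free from $\Gamma_Q$. We realize the coarse bimodule $\F\otimes\F$ as the closed span $\K$ of the words $a\circ e_\star\circ b$, where $e_\star$ is one such letter.

\subsection{Products of four Wick polynomials}

The trace of a product of words is a sum over the pairings of equal letters in which no pair lies inside one word. Each crossing of an $i$-pair with a $j$-pair has weight $q_{ij}$. This follows by induction from \eqref{wick} and the moment formula of \cite{BS94}; compare \cite{EP}. Grouping the pairs according to the two words they join gives
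\begin{equation}\label{four}
\tau(axby)=\sum q(a_2,x_2)\,\tau(a_3x_1)\tau(x_3b_1)\tau(b_3y_1)\tau(y_3a_1)\,\tau(a_2b_2)\tau(x_2y_2).
\end{equation}
A \emph{term} of \eqref{four} is the part in which the lengths of all the subwords are prescribed. For a term we always put $m=|a_2|$ and $k=|x_2|$.

\begin{lemma}\label{term}
Let $a,x,b,y$ be homogeneous.
\begin{enumerate}
\item[(a)] Each term is at most $Kq_\infty^{mk}\|a\|_2\|x\|_2\|b\|_2\|y\|_2$ in modulus.
\item[(b)] If $a\otimes b$ is replaced by a tensor $\zeta\in\F_i\otimes\F_j$ in $N$ letters, each term is at most $Kq_\infty^{mk}N^{m/2}\|\zeta\|_2\|x\|_2\|y\|_2$ in modulus.
\end{enumerate}
Here $K$ depends only on an upper bound for $q_\infty$.
\end{lemma}

\begin{proof}
By (F1), the components of the iterate of $\Delta$ are uniformly bounded. Choose an orthonormal basis $(f_\alpha)$ of $\F_m$ in which each vector is a real combination of rearrangements of one word. Write $\tau(a_2b_2)=\sum_\alpha\ip{a_2,f_\alpha}\ip{b_2,f_\alpha^*}$, and let $\zeta_\alpha$ be the resulting tensor in the legs $a_1,a_3,b_1,b_3$. By Cauchy--Schwarz, $\sum_\alpha\|\zeta_\alpha\|_2$ is at most $K\|a\|_2\|b\|_2$ in case (a), and at most $KN^{m/2}\|\zeta\|_2$ in case (b). For fixed $\alpha$, the factor $q(f_\alpha,\cdot)$ acts on $\F_k$ with norm at most $q_\infty^{mk}$. The remaining pairings form the trace of a product of three Hilbert--Schmidt operators, given by $\zeta_\alpha$, $x$ and $y$.
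\end{proof}

Part (a) of the next statement is Bo\.zejko's Haagerup inequality \cite{Boz}.

\begin{cor}\label{haag}
Let $\zeta\in\F_i\otimes\F_j$ involve finitely many letters.
\begin{enumerate}
\item[(a)] $\|a\|\le K(n+1)\|a\|_2$ for $a\in\F_n$.
\item[(b)] Both $\|\zeta\|_{\min}$ and $\lim_n\|x\mapsto\zeta\#P_{\ge n}x\|_{\F\to\F}$ are at most $K(i+1)(j+1)\|\zeta\|_2$.
\item[(c)] Let $N<\infty$ and $0<\theta_0<\theta<1$, and suppose $\|P_dv\|_2\le\theta_0^d$ for all $d$. Then for $n>i+j$,
\[
\|P_n(\zeta\#v)\|_2\le K\theta^{n-i-j}\|\zeta\|_2,
\]
where $K$ may also depend on $N,\theta_0,\theta$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{four}, the operator $x\mapsto\zeta\#x$ is a finite sum indexed by the lengths of the subwords of $a$ and $b$, and each summand shifts the degree by a fixed amount. There are $(i+1)(j+1)$ summands with $m=0$, each of norm at most $K\|\zeta\|_2$. Those with $m\ge1$ vanish on $\K$ and have norm $O(q_\infty^{n-i-j})$ on $\F_n$. This proves (b), and (a) is the case $\zeta=a\otimes1$.

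For (c), take $x=P_dv$ and $y\in\F_n$. There are at most $(d+1)^2$ terms, and each has $n\le(i-m)+(j-m)+k$. Hence $k\ge2m$, so that $q_\infty^{mk}N^{m/2}\le K$, and also $d\ge k\ge n-i-j$. Now sum over $d$.
\end{proof}

\subsection{Free difference quotients}

Let $\partial_j$ and $\ds_j$ be Voiculescu's free difference quotients and cyclic derivatives \cite{Voi98,Voi02}. On a monomial $p$ they are $\partial_jp=\sum_{p=aX_jb}a\otimes b$ and $\ds_jp=\sum_{p=aX_jb}ba$. For words define $\hat u=(-1)^{|u|}\prod_{r<s}q_{u(r)u(s)}\,u^*$ and
\begin{gather*}
\kappa_jw=\sum_{w=a\circ e_j\circ b}a\otimes b,\qquad
\Psi_j(a\otimes b)=\sum q(e_j,b_1)\tau(a_2b_1)\,a_1\otimes b_2,\\
\Theta_j(a\otimes b)=\sum q(e_j,b_1)\tau(a_2\hat b_1)\,a_1\otimes b_2 .
\end{gather*}
The following is a form of the formulas in \cite{MS,Yan}.

\begin{lemma}\label{dq}
$\Theta_j=\Psi_j^{-1}$ and $\partial_j=\Theta_j\kappa_j$.
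\end{lemma}

\begin{proof}
For a nonempty word $u$ we have $\sum\hat u_1\circ u_2=0$, since moving the first letter of $u$ from one subword to the other changes only the sign of a summand. Together with $\sum\tau(a_2u)\tau(a_1u')=\tau(a(u\circ u'))$ and coassociativity, this gives $\Psi_j\Theta_j=1$. Both maps are unitriangular with respect to degree, so they are mutually inverse.

Adjoin a letter $e'$ with the same row as $e_j$, and let $X'$ be its variable. Replacing one letter $e_j$ by $e'$ in all possible ways commutes with each $l_i^*$. Hence \eqref{wick} gives, by induction, $\partial_jw\#X'=\iota\kappa_jw$, where $\iota(a\otimes b)=a\circ e'\circ b$. By \eqref{four}, $\zeta\#X'=\iota\Psi_j\zeta$. Since $\iota$ is injective, $\Psi_j\partial_j=\kappa_j$.
\end{proof}

\begin{lemma}\label{dqbound}
Let $N<\infty$ and $0<\theta<1$. For $p\in\F_n$ and $i+k<n$,
\[
\|(P_i\otimes P_k)\partial_jp\|_2\le K\theta^{n-i-k}\|p\|_2,
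\]
where $K$ depends only on $N$, $\theta$ and an upper bound for $q_\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{dq} and (F2), the functional $(\tau\otimes\tau)\partial_j$ vanishes in even degrees and has norm at most $K^{m+1}q_\infty^{m(m+1)/2}$ on $\F_{2m+1}$. It therefore equals $\tau(\xi_j\,\cdot)$, where the components of $\xi_j$ decay faster than any exponential. Let $a\in\F_k$ and $b\in\F_i$, and write $\partial_jp=\sum p'\otimes p''$. Expand $(\tau\otimes\tau)\partial_j(bpa)$ by the Leibniz rule. The summands in which $a$ or $b$ is differentiated vanish, because $p$ is orthogonal to polynomials of lower degree. Thus $\sum\tau(bp')\tau(p''a)=\tau(a\xi_jb\,p)$, and Corollary \ref{haag}(c) applies.
\end{proof}

\begin{lemma}\label{cross}
For words put $\chi_j(a\otimes b)=|b|\,q(e_j,b)\tau(ab)$. If $p$ is a monomial, then $\frac12\chi_j(\partial_j\ds_jp)$ is the sum over pairings which gives $\tau(p)$, with each weight multiplied by $\sum_\gamma\mathrm{cr}(\gamma)$. Here $\gamma$ runs over the $j$-pairs and $\mathrm{cr}(\gamma)$ is the number of pairs crossing $\gamma$.
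\end{lemma}

\begin{proof}
Adjoin a variable $X'$ whose row is $s$ times the $j$-th row. For words, $\tau(aX'bX')=s^{|b|}q(e_j,b)\tau(ab)$. Evaluated on $\partial_j\ds_jp$, this functional counts twice each pairing of $p$ with a marked $j$-pair $\gamma$, with the extra weight $s^{\mathrm{cr}(\gamma)}$. Differentiate at $s=1$.
\end{proof}

\subsection{The malleable deformation}\label{mall}

Let $M=L(\FF_r)$ and $\tilde M=M*L(\FF_r)$. Rotating one semicircular generating system into the other gives trace-preserving automorphisms $\alpha_t$ of $\tilde M$, and changing the sign of the second gives an automorphism $\beta$ \cite{Pop07}. We have $\beta|_M=\mathrm{id}$ and $\beta\alpha_t=\alpha_{-t}\beta$, and $\alpha_t\to\mathrm{id}$ pointwise in $L^2$ as $t\to0$. The $M$-bimodule $L^2(\tilde M)\ominus L^2(M)$ is a multiple of the coarse one. So is $L^2(\tilde M)$ with its left action twisted by $\alpha_{\pi/2}$. For $r<\infty$ and $0<t<\pi/2$, the operator $E_M\alpha_t$ is compact on $L^2(M)$.

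\section{Construction of transport along a path of arrays}

Let $N<\infty$ and let $(Q_t)_{0\le t\le1}$ be a $C^1$ path of structure arrays. We regard the traces $\tau_t$ as functionals on the fixed algebra $\ps$. An \emph{admissible field} is a family of self-adjoint $v_{t,j}\in L^2(\tau_t)$, with Wick coefficients measurable in $t$, such that for some $K$ and $\theta_0<1$ and all $t$,
\begin{equation}\label{cont}
\|P_nv_{t,j}\|_2\le K\theta_0^n,\qquad \frac d{dt}\tau_t(p)=\sum_j\tau_t(v_{t,j}\ds_jp)\quad(p\in\ps).
\end{equation}
Fix such a field and $\theta\in(\theta_0,1)$. Norms at time $t$ are those of $\A_{Q_t}$ and $L^2(\tau_t)$, and derivatives of Lipschitz curves are taken almost everywhere. For a Lipschitz curve $p_t$ of polynomials of bounded degree, set
\[
\nabla p_t=\dot p_t+\sum_j\partial_jp_t\#v_{t,j}\in\A_{Q_t}.
\]
This is a $*$-derivation, and $\frac d{dt}\tau_t(p_t)=\tau_t(\nabla p_t)$. Consequently
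\begin{equation}\label{metric}
\frac d{dt}\ip{p_t,r_t}=\ip{\nabla p_t,r_t}+\ip{p_t,\nabla r_t},\qquad\Big|\frac d{dt}\|p_t\|_2\Big|\le\|\nabla p_t\|_2 .
\end{equation}
For a fixed linear combination $x$ of words, let $W_tx$ be its Wick polynomial at time $t$, and put $\Upsilon_tx=\nabla(W_tx)$, regarded as a vector in the Fock space of $Q_t$.

\begin{lemma}\label{blocks}
For $m\ne n$ we have $P_m\Upsilon_tP_n=-(P_n\Upsilon_tP_m)^*$. For all $m,n,t$,
\[
\|P_m\Upsilon_tP_n\|\le K(1+\min(m,n))\,\theta^{|m-n|}.
\]
\end{lemma}

\begin{proof}
Words of different lengths are orthogonal at all times, so the first claim follows from \eqref{metric}. We may therefore assume $m\ge n$. If $x$ has degree $n$, then $\dot W_tx$ has degree less than $n$ and does not contribute. Lemma \ref{dqbound} and Corollary \ref{haag}(c) give
\[
\|P_m\Upsilon_tx\|_2\le K\sum_{i+k<n}\theta^{m-i-k}\theta^{n-i-k}\|x\|_2\le Kn\theta^{m-n}\|x\|_2.\qedhere
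\]
\end{proof}

\begin{lemma}\label{galerkin}
Let $p\in\ps$ and $s\in[0,1]$. There are Lipschitz curves $p^\ell_t$ of polynomials, with $p^\ell_s=p$, such that $\sup_{\ell,t}\|p^\ell_t\|<\infty$ and $\|\nabla p_t^\ell\|_2\to0$ uniformly in $t$ as $\ell\to\infty$. For each $t$, the sequence $p_t^\ell$ converges in $\A_{Q_t}$. The curves are self-adjoint if $p$ is, and constant if $\nabla p=0$.
\end{lemma}

\begin{proof}
For $\ell\ge\deg p$, solve the finite-dimensional linear equation $\dot x=-P_{\le\ell}\Upsilon_tx$ with $W_sx(s)=p$, and put $p_t^\ell=W_tx(t)$. The last assertion follows from uniqueness of the solution. Write $x_n=P_nx$. By \eqref{metric},
\[
\frac d{dt}\|x_n\|_2^2=-2\sum_{m\ne n}\operatorname{Re}\ip{\Upsilon_tx_m,x_n}.
\]
With $w_n=(1+n)^6$, Lemma \ref{blocks} gives
\begin{align*}
\Big|\frac d{dt}\sum_nw_n\|x_n\|_2^2\Big|&=\Big|\sum_{m\ne n}(w_m-w_n)\operatorname{Re}\ip{\Upsilon_tx_m,x_n}\Big|\\
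&\le K\sum_{m,n}(1+|m-n|)^4\theta^{|m-n|}\sqrt{w_mw_n}\,\|x_m\|_2\|x_n\|_2\le K\sum_nw_n\|x_n\|_2^2 .
\end{align*}
By Gronwall's inequality, $\|x_n\|_2\le K(1+n)^{-3}$ uniformly in $\ell$ and $t$. Hence $\nabla p^\ell_t=P_{>\ell}\Upsilon_tx$ tends to $0$ uniformly, and by \eqref{metric} the sequence $p_t^\ell$ is Cauchy in $L^2$. By Corollary \ref{haag}(a), $\|W_tx_n\|\le K(1+n)^{-2}$, so the sequence is bounded and Cauchy in operator norm.
\end{proof}

\begin{theorem}\label{flow}
If an admissible field exists, there is a trace-preserving isomorphism $\pi\colon\A_{Q_0}\to\A_{Q_1}$. It satisfies $\pi(X_j)=X_j$ whenever $v_{t,j}=0$ for all $t$.
\end{theorem}

\begin{proof}
Let $p^\ell_t$ be the tuple of curves given by Lemma \ref{galerkin} for $X_1,\dots,X_N$ and $s=0$, and let $Y=\lim_\ell p_1^\ell$. For a polynomial $f$, the Leibniz rule shows that $\|\nabla f(p_t^\ell)\|_2\to0$ uniformly. Thus $\tau_1(f(Y))=\tau_0(f)$. The traces are faithful, so $X\mapsto Y$ extends to a trace-preserving embedding $\pi$.

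Now let $r^k_t$ be the curves for $X_j$ and $s=1$, and take $f=r_0^k$. The curves $f(p_t^\ell)$ and $r_t^k$ agree at $t=0$. Letting $\ell\to\infty$ in \eqref{metric} gives $\|\pi(r_0^k)-X_j\|_2\le\int_0^1\|\nabla r_t^k\|_2\,dt$. Hence $X_j=\pi(\lim_kr_0^k)$, and $\pi$ is onto.
\end{proof}

\section{Application to mixed $q$-Gaussian algebras}

We free one generator at a time.

\begin{prop}\label{step}
Let $N<\infty$ and $\sigma^2:=\sum_{j\le N}q_{Nj}^2<1$. Then $\A_Q$ is generated by $C^*(1,X_1,\dots,X_{N-1})$ and a standard semicircular variable free from it.
\end{prop}

\begin{proof}
Obtain $Q_t$ by multiplying the last row and the last column of $Q$ by $t$, so that the corner entry becomes $t^2q_{NN}$. At $t=0$ the variable $X_N$ is semicircular and free from the others. By Lemma \ref{cross},
\[
\frac d{dt}\tau_t(p)=\frac1{2t}\chi_N(\partial_N\ds_Np),
\]
where $\chi_N$ is formed with $Q_t$. In each degree, $t^{-1}\chi_N$ is a polynomial in $t$. It is supported on the spaces $\F_n\otimes\F_n$. Its norm there is $n/t$ times the Hilbert--Schmidt norm of $w\mapsto q(e_N,w)w$ on $\F_n$, and so is at most $n\sigma^n$.

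Define $v_{t,N}$ by $\tau_t(v_{t,N}\,p)=\frac1{2t}\chi_N(\partial_Np)$, and put $v_{t,j}=0$ for $j<N$. Choose $\theta<1$ with $\theta^2>\sigma$. Lemma \ref{dqbound} gives
\[
\|P_dv_{t,N}\|_2\le K\sum_{2n<d}n\sigma^n\theta^{d-2n}\le K\theta^d .
\]
The defining functional is Hermitian, so $v_{t,N}$ is self-adjoint, and its Wick coefficients are continuous in $t$. Thus the field is admissible, and Theorem \ref{flow} applies.
\end{proof}

The next argument follows the method of \cite{Oza,BCKW,Cas}.

\begin{prop}\label{sharp}
Let $N=\infty$. Put $q_{ij}=q$ if exactly one of $i,j$ is at most $n$, and $q_{ij}=0$ otherwise. If $nq^2>1$, then $\Gamma_Q$ has no trace-preserving embedding into $L(\FF_2)$.
\end{prop}

\begin{proof}
Suppose $\Gamma_Q\subset M=L(\FF_2)$. Let $\zeta=\sum w\otimes w^*$, summed over the words of length $m$ in the first $n$ letters. These words are orthonormal, and $\ip{\zeta\#X_j,X_j}=(nq)^m$ for $j>n$. Since $\|X_j\|=2$, the numbers $\ip{\zeta\#\alpha_t(X_j),\alpha_t(X_j)}$ tend to $(nq)^m$ as $t\to0$, uniformly in $j>n$. For fixed $t$, compactness gives $\|E_M\alpha_t(X_j)\|_2\to0$ as $j\to\infty$. So $\alpha_t(X_j)$ lies asymptotically in a multiple of the coarse bimodule. Hence $|nq|^m\le\|\zeta\|_{\min}\le K(m+1)^2n^{m/2}$ for all $m$, which forces $nq^2\le1$.
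\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
Apply Proposition \ref{step} to the upper left $n\times n$ corner of $Q$ to obtain $S_n$. These variables have the stated properties. In Proposition \ref{sharp} the sums in \eqref{rows} are at most $nq^2$, which can be any number greater than $1$, and every free group factor embeds in $L(\FF_2)$.
\end{proof}

\section{Isomorphism below the threshold}

From now on $q_{ij}\equiv q$ and $N<\infty$, and we put $c=q\sqrt N$. Tuples $h=(h_i)_{i\le N}$ of vectors carry the norm $\|h\|^2=\frac1N\sum_i\|h_i\|_2^2$. We view a tuple of degree $n$ as a tensor with $n+1$ legs, by placing the index $i$ at an extra point $0$ to the left of the letters.

\subsection{Ternary trees}

For tuples $A,B,C$ define
\[
[A,B,C]_i=N^{-1/2}\sum_jA_j\circ B_i\circ C_j .
\]
A \emph{tree} is an expression built from $X=(e_i)$ by this operation, and $n(A)$ is the number of brackets in $A$. The number of trees with $n(A)=n$ is $T_n=\frac1{2n+1}\binom{3n}n$, so $T_n^{1/n}\to27/4$.

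A tree with $n$ brackets has $2n+1$ letters. One of them, the \emph{root}, carries the index $i$ and is regarded as paired with the point $0$. The others are joined in $n$ pairs, called \emph{chords}. We use two facts.
\begin{enumerate}
\item[(T1)] Every gap between consecutive letters is spanned by a chord. The crossing graph of the $n+1$ pairs is connected. In particular, no nonempty interval of letters is a union of chords.
\item[(T2)] Suppose the letters are split into three intervals, with the root in the middle one. Suppose that exactly one chord joins different intervals, and that it joins the outer two. Then the tree is $[A,B,C]$, where $A,B,C$ occupy the three intervals.
\end{enumerate}
Fact (T1) follows by induction. For (T2), write the tree as $[A,B,C]$. The chord joining the roots of $A$ and $C$ is the outermost chord over the root, so it is the distinguished one. No other chord spans the two dividing gaps, so by (T1) they are not interior to $A$, $B$ or $C$.

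By (T2), distinct trees have distinct pairings. For fixed trees and bounded $c$, it follows that $\ip{A,B}=\delta_{AB}+O(N^{-1/2})$.

\subsection{Cyclic gradients}

In the rest of this section $|c|\le3$ and $N$ is large. Constants are absolute unless a dependence is shown. The maps $\Psi=\Psi_j$ and $\Theta=\Theta_j$ do not depend on $j$. Put $\Psi'=\diamond\Psi\diamond$ and $\Theta'=\diamond\Theta\diamond$. By coassociativity, the homogeneous parts of $\Theta$ commute with $\Theta'$. Define a unitriangular operator on $\ps$ by
\[
Zw=\sum q^{|w_1|}\tau(w_3\hat w_1)\,w_2 .
\]

\begin{lemma}\label{factor}
We have $\kappa_jZ=\Theta'(1+E)\kappa_j$. Here $E=\sum_{m\ge1}E_m$, the operator $E_m$ lowers the total degree by $2m$, and $\|E_m\|\le(KN^{-1/2})^m$ on $\F\otimes\F$.
\end{lemma}

\begin{proof}
Explicitly, $Zw$ is a sum over sets $\pi$ of disjoint ordered pairs $(s,t)$ of positions with $w(s)=w(t)$, where $s$ goes to $w_1$ and $t$ to $w_3$. These positions are deleted, and the coefficient is $(-1)^{|\pi|}q^{e(\pi)}$, where
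\begin{align*}
e(\pi)={}&\sum_{(s,t)}\big(1+1_{t<s}+\#\{u<s\}+\#\{u>t\}\big)\\
&+\sum_{\{(s,t),(s',t')\}}\big(1+1_{t<s'}+1_{t'<s}+1_{(s-s')(t-t')<0}\big)
\end{align*}
and $u$ runs over the positions not deleted. Let $z$ be the position at which $\kappa_j$ cuts. Write $\pi=\pi'\sqcup\pi''$, where $\pi'$ consists of the pairs with $s<z<t$.

We claim that $e(\pi)$ is the exponent for deleting $\pi''$ first, plus the exponent for deleting $\pi'$ from what remains. In that sum, two pairs $(s,t)\in\pi'$ and $(s',t')\in\pi''$ interact through $1_{s<s'}+1_{t<s'}+1_{s>t'}+1_{t>t'}$. So we need
\[
1_{s<s'}+1_{t>t'}=1+1_{(s-s')(t-t')<0}.
\]
This fails only if $s'<s$ and $t<t'$, and then $(s',t')$ would belong to $\pi'$. The claim follows. The sum over $\pi'$ is $\Theta'$, and we let $E_m$ be the sum over the sets $\pi''$ with $m$ pairs.

Each pair of $\pi''$ has $z<s$ or $z>t$, and so receives an additional factor $q$ from $u=z$. Thus $E_m$ is a sum of at most $(m+1)^2$ operators of the following kind. One applies a component of the iterate of $\Delta$ to each leg, multiplies by a scalar of modulus at most $|q|^{2m}$ depending only on degrees, and applies a functional to the $2m$ extracted letters. That functional is a sum of pairings indexed by some permutations $\varsigma\in S_m$, with weights $q^{\mathrm{inv}(\varsigma)}$. By (F2) its norm is at most $K^mN^{m/2}$. Hence $\|E_m\|\le(Kq^2\sqrt N)^m$.
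\end{proof}

For $1<r\le2$ and a tuple $f$, put $|f|_r^2=\sum_nr^{-2n}\|P_nf\|^2$. Given $p\in\ps$, let $g=\ds p$ and $f=Z^{-1}g$. Lemmas \ref{dq} and \ref{factor} give
\begin{equation}\label{dg}
\partial_jg_i=\Theta\Theta'(1+E)\kappa_jf_i .
\end{equation}

\begin{lemma}\label{taudot}
For $N$ large, $|\frac d{dq}\tau_q(p)|\le K_N|f|_r$.
\end{lemma}

\begin{proof}
Let $\dot\Psi$ and $\dot\Theta$ be obtained by multiplying the part of $\Psi$ or $\Theta$ that lowers the degree by $2m$ by $m/q$. This is also meaningful at $q=0$. From $\Psi\Theta=1$ we get $\dot\Psi\Theta=-\Psi\dot\Theta$. Since $(\tau\otimes\tau)\Psi=(\tau\otimes\tau)\Psi'$,
\[
(\tau\otimes\tau)\dot\Psi\Theta\Theta'=-(\tau\otimes\tau)\Psi'\Theta'\dot\Theta=-(\tau\otimes\tau)\dot\Theta .
\]
Every crossing involves two pairs, so Lemma \ref{cross} and \eqref{dg} give
\[
\frac d{dq}\tau_q(p)=\frac14\sum_i(\tau\otimes\tau)\dot\Psi\partial_ig_i=-\frac14\sum_i(\tau\otimes\tau)\dot\Theta(1+E)\kappa_if_i .
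\]
The functional $(\tau\otimes\tau)\dot\Theta$ is supported on the spaces $\F_m\otimes\F_m$, where its norm is $m|q|^{m(m+1)/2-1}N^{m/2}\le N(KN^{-1/2})^m$. By (F1) and (F2), $\|\kappa_iP_d\|\le K^d$. So only odd degrees contribute, and $P_{2n+1}f$ contributes at most $K_N(KN^{-1/2})^n\|P_{2n+1}f\|$. Summing over $n$ proves the lemma.
\end{proof}

\begin{lemma}\label{coercive}
Let $c_0^2<27/4$. There are $r\in(1,2]$ and $K=K(c_0)$ such that $|f|_r\le K|g|_r$ for all large $N$, all $|c|\le c_0$ and all $p\in\ps$.
\end{lemma}

\begin{proof}
Choose $n$ and $r$ with $c_0^nr^{2n}T_n^{-1/2}<1$. Write $f'\sim f''$ if $|f'-f''|_r\le K|g|_r+KN^{-1/2}|f|_r$, where $K$ may depend on $n$. Let $U$ rotate the legs of a tuple cyclically, the leg $0$ included. Let $V$ be $N^{-1/2}$ times the contraction of the two neighbours of $0$, that is, of the first and last letters; it is zero in degrees below $2$. By (F1) and (F2), $U^{\pm1}$ and $V$ are uniformly bounded for $|\cdot|_r$.

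\emph{First, $f\sim U^{\pm1}f$.} A cyclic gradient satisfies $\partial_jg_i=\diamond\partial_ig_j$. The map $\Theta\Theta'$ is invertible and commutes with $\diamond$, so \eqref{dg} gives
\[
(1+E)\kappa_jf_i=\diamond(1+E)\kappa_if_j .
\]
Apply $\tau\otimes1$. The parts without $E$ are the coefficients of $f$ and of its rotation in positive degrees. In degree $0$ rotation is trivial. The parts with $E_m$ involve only cuts within $2m+1$ letters of an end of the word. By (F2) they have norm at most $(KN^{-1/2})^m$, and they lower the degree by $2m$. Their sum is $O(N^{-1/2})$ for $|\cdot|_r$.

\emph{Second, $f\sim cVf$.} The part of $Z$ which lowers the degree by $2m$ has norm at most $K|q|^{m(m+1)/2}N^{m/2}$. The sum of these parts over $m\ge2$ is therefore $O(N^{-1/2})$ for $|\cdot|_r$. By (F3), the part with $m=1$ is $-cV+O(q)$. Now use $g=Zf$.

For a tree $A$ with $n$ brackets, let $V_A$ contract the legs $0,\dots,2n$ against $A$, the root becoming the new leg $0$. It is zero on tensors with fewer legs. Every tree arises from a single letter by successively surrounding a letter with a chord. Hence $V_A$ is a product of $n$ factors $V$ and a bounded number of factors $U^{\pm1}$, and $f\sim c^nV_Af$. Averaging gives
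\[
f\sim c^nT_n^{-1}\sum_{n(A)=n}V_Af .
\]
The trees are asymptotically orthonormal. So by (F3), $\sum_AV_A$ has norm at most $(1+o(1))r^{2n}T_n^{1/2}$ for $|\cdot|_r$ as $N\to\infty$. By the choice of $n$ and $r$, all the terms in $|f|_r$ can be absorbed on the left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $c_0^2=27/4-\varepsilon$, which we may assume positive, and let $N$ be large. By Lemmas \ref{taudot} and \ref{coercive},
\[
\Big|\frac d{dq}\tau_q(p)\Big|\le K|\ds p|_r\qquad(p\in\ps,\ |c|\le c_0),
\]
with $K$ depending on $N$ and $c_0$. The Riesz representation theorem on the closure of $\ds\ps$ gives a tuple $v_q$ with $\sum_nr^{2n}\|P_nv_q\|^2\le K$ and $\frac d{dq}\tau_q(p)=\sum_j\tau_q(v_{q,j}\ds_jp)$. The representing vectors for polynomials of degree at most $\ell$ depend continuously on $q$, and they converge to $v_q$ as $\ell\to\infty$. So $v_q$ is measurable. Replacing it by its self-adjoint part preserves both properties. After rescaling time we have an admissible field on the segment from $0$ to $q$, and Theorem \ref{flow} applies.
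\end{proof}

\section{Non-isomorphism above the threshold}

Let $M=\Gamma_q(\R^N)$ and $\A=\A_q(\R^N)$, with $q\ne0$. Define
\[
\mu(A,B,C)_i=\frac1{qN}\sum_jA_jB_iC_j .
\]
Given a self-adjoint tuple $Y\in\A^N$ and $\lambda\in\R$, define in any $\A$-bimodule
\begin{gather*}
Hh=\mu(h,Y,Y)+\mu(Y,h,Y)+\mu(Y,Y,h)-\lambda h,\qquad\Phi x=\frac1N\sum_jY_jxY_j,\\
\nu(h)=\Big\|\frac1N\sum_jh_jY_j\Big\|^2+\Big\|\frac1N\sum_jY_jh_j\Big\|^2 .
\end{gather*}
The operators $H$ and $\Phi$ are self-adjoint.

\subsection{A rigidity criterion}

\begin{prop}\label{rigid}
Suppose that $Y$, $\lambda$, a number $G>0$ and an element $\Lambda\in\A$ satisfy:
\begin{enumerate}
\item[(a)] $\frac1N\sum_jY_j^2=G$, and $\mu(Y,Y,Y)_i-\lambda Y_i+\Lambda Y_i+Y_i\Lambda^*=0$ for all $i$;
\item[(b)] $\|\Phi\|<G$ on $(\F\ominus\mathbb C)\oplus\K$;
\item[(c)] $\ip{Hh,h}\le-\gamma\|h\|^2+K\nu(h)$ on $\K^N$, for some $K$ and some $\gamma>2\|\Lambda\|$.
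\end{enumerate}
Then $M$ is not a free group factor.
\end{prop}

\begin{proof}
Suppose $M=L(\FF_r)$, and use the notation of Subsection \ref{mall}. The algebra $\tilde M$ is also a mixed $q$-Gaussian algebra, obtained from $M$ by adjoining $r$ letters with zero rows. By (b), $\|\Phi\|<G$ on $L^2(\tilde M)\ominus\mathbb C$. Constants in this proof may depend on all the data.

\emph{Step 1: almost intertwiners.} For $\phi\in\operatorname{Aut}\tilde M$ and $\eta\in L^2(\tilde M)$, put
\[
D_\phi(\eta)=\|(\phi(Y_j)\eta-\eta Y_j)_j\|,\qquad\delta(t)=\inf\{D_{\alpha_t}(\eta):\|\eta\|_2=1\}.
\]
Recall that $\|[y,f(z)]\|_2\le\|[y,z]\|_2$ for self-adjoint $z$ and $1$-Lipschitz $f$. Apply this to $y=\phi(Y_j)\oplus Y_j$ and $z=\left(\begin{smallmatrix}0&\eta\\\eta^*&0\end{smallmatrix}\right)$, with $\eta\in\tilde M$. It shows that truncating the singular values of $\eta$ does not increase $D_\phi$, and that $D_{\mathrm{id}}(|\eta|)\le\sqrt2D_\phi(\eta)$. Write $\eta=u|\eta|$ with $u$ unitary. If $\|\eta\|_2=1$, the spectral gap of $\Phi$ gives
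\begin{equation}\label{polar}
\||\eta|-1\|_2\le KD_\phi(\eta),\qquad D_\phi(u)\le KD_\phi(\eta).
\end{equation}
Testing on $\alpha_t(u)u$ gives $\delta(2t)\le K\delta(t)$. Also $\delta(\pi/2)>0$ by (b), and $\delta(t)\to0$ as $t\to0$. So among the numbers $2^{-k}\pi$ there are $t_n\to0$ with
\begin{equation}\label{double}
\delta(2t_n)\ge\delta(t_n)=:\delta_n>0 .
\end{equation}
Choose unit vectors $\eta_n'=u_n|\eta'_n|$ in $\tilde M$ with $D_{\alpha_{t_n}}(\eta'_n)\le(1+\frac1n)\delta_n$. Put $\phi_n=\operatorname{Ad}(u_n^*)\alpha_{t_n}$ and $\eta_n=\min(|\eta_n'|,2)$. Then
\[
D_{\phi_n}(\eta_n)\le(1+\tfrac1n)\delta_n,\qquad\|\eta_n-1\|_2\le K\delta_n,\qquad\|\phi_n(Y_j)-Y_j\|_2\le K\delta_n .
\]
Since $D_{\mathrm{id}}(u_n)\to0$, the $u_n$ are asymptotically scalar in $L^2$. Hence $\phi_n\to\mathrm{id}$ pointwise in $L^2$.

\emph{Step 2: the limit bimodule.} Let $\HH$ be the Hilbert space ultrapower of $L^2(\tilde M)$ along a free ultrafilter $\omega$. It is an $\A$-bimodule under $a\cdot(x_n)\cdot b=(\phi_n(a)x_nb)$. Let $\HH_0\subset\HH_1$ be the closures of the sequences bounded in operator norm in $M$ and in $\tilde M$, respectively. On $\HH_1$ the sequence $(\phi_n(a))$ acts as $a$, so both are sub-bimodules. We claim that $\HH\ominus\HH_0$ is weakly contained in $\K$.

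The bimodule $\HH_1\ominus\HH_0$ lies in an ultrapower of $L^2(\tilde M)\ominus L^2(M)$, so the claim holds for it. The space $\HH_1^\perp$ consists of the sequences with $\lim_\omega\|x_n\|_1=0$. It is stable under absolute values, adjoints and $(\phi_n^{-1})$. By Corollary \ref{haag}(a) and duality, $\lim_\omega\|P_{\le d}x_n\|_2=0$ for such a sequence and each $d$. Let $\zeta=\sum s_\alpha a_\alpha\otimes b_\alpha$ be a Schmidt decomposition in $\F_i\otimes\F_j$, and let $x,y\in\HH_1^\perp$. Polar decomposition and Cauchy--Schwarz give
\[
\Big|\sum s_\alpha\tau(y_n^*\phi_n(a_\alpha)x_nb_\alpha)\Big|^2\le
\Big\langle\sum s_\alpha\phi_n(a_\alpha)|x_n^*|\phi_n(a_\alpha)^*,|y_n^*|\Big\rangle
\Big\langle\sum s_\alpha b_\alpha^*|x_n|b_\alpha,|y_n|\Big\rangle .
\]
The tensors $\sum s_\alpha a_\alpha\otimes a_\alpha^*$ and $\sum s_\alpha b_\alpha^*\otimes b_\alpha$ have $L^2$-norm $\|\zeta\|_2$. By Corollary \ref{haag}(b), $\zeta$ acts on $\HH_1^\perp$ with norm at most $K(i+1)(j+1)\|\zeta\|_2$. Hence any $\zeta\in\ps\otimes\ps^{op}$ of degree $d$ acts with norm at most $K(d+1)^4\|\zeta\|_{\min}$. As in \cite{CHH}, we apply this to high powers of $\zeta^*\zeta$ to remove the factor $K(d+1)^4$. This proves the claim. In particular, the inequality (c) holds on $(\HH\ominus\HH_0)^N$.

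\emph{Step 3: the limit derivation.} Put $d_n(a)=\delta_n^{-1}(\phi_n(a)\eta_n-\eta_na)$, so that $d_n(ab)=d_n(a)b+\phi_n(a)d_n(b)$. Let $h_j=(d_n(Y_j))_n\in\HH$. Then $\|h\|\le1$. For $x=(x_n)\in\HH$, testing the definition of $\delta_n$ on $\eta_n+\delta_nx_n$ gives $\|(h_j+Y_j\cdot x-x\cdot Y_j)_j\|\ge1$. Therefore $\sum_j(Y_j\cdot h_j-h_j\cdot Y_j)=0$. Differentiating the first relation in (a) gives the same identity with a plus sign. So
\begin{equation}\label{gauge}
\sum_jY_j\cdot h_j=\sum_jh_j\cdot Y_j=0 .
\end{equation}

Let $z_n=\phi_n(\Lambda)-\Lambda$. The second relation in (a) gives $\|z_nY_i+Y_iz_n^*\|_2\le K\delta_n$. Multiplying on the right by $Y_i$ and averaging yields $\|Gz_n+\Phi z_n^*\|_2\le K\delta_n$. Since $\tau(z_n)=0$, we get $\|z_n\|_2\le K\delta_n$. Thus $d_n(\Lambda)$ and $d_n(\Lambda^*)$ define vectors $x',x''\in\HH$, and
\[
(Hh)_i+\Lambda\cdot h_i+h_i\cdot\Lambda^*+x'\cdot Y_i+Y_i\cdot x''=0 .
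\]
Let $h'$ be the component of $h$ in $(\HH\ominus\HH_0)^N$. It also satisfies \eqref{gauge}. Pairing the last equation with $h'$ gives $\ip{Hh',h'}\ge-2\|\Lambda\|\|h'\|^2$. By (c), $h'=0$. Thus $h\in\HH_0^N$.

Let $\zeta_n=\delta_n^{-1}(\eta_n-1)$, and let $\zeta_0$ be the component of $(\zeta_n)$ in $\HH_0$. The vector $h_j-h_j^*$ is represented by the commutators $[\phi_n(Y_j)+Y_j,\zeta_n]$. It lies in $\HH_0$, so it equals $2[Y_j,\zeta_0]$. By \eqref{gauge} and its adjoint, $h-h^*$ is orthogonal to $([Y_j,\zeta_0])_j$. Hence $h=h^*$.

\emph{Step 4: doubling.} Put $\xi_n=\eta_n\beta(\eta_n)$, so that $\|\xi_n\|_2\to1$. Then
\[
\delta_n^{-1}\big(\phi_n(Y_j)\xi_n-\xi_n\beta\phi_n(Y_j)\big)=d_n(Y_j)\beta(\eta_n)-\eta_n\beta(d_n(Y_j))^* .
\]
The $\eta_n$ are bounded and tend to $1$ in $L^2$, and $\beta$ is trivial on $\HH_0$. So the right side represents $h_j-h_j^*=0$. Since $\beta\phi_n(Y_j)=\beta(u_n)^*\alpha_{-t_n}(Y_j)\beta(u_n)$, the vectors $\alpha_{t_n}(u_n\xi_n\beta(u_n)^*)$ show that $\lim_\omega\delta(2t_n)/\delta_n=0$. This contradicts \eqref{double}.
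\end{proof}

\subsection{The technical estimates}

Fix a sequence of pairs $(N,q)$ with $N\to\infty$, $|q|\le\rho$ and $c^2\ge27/4+\varepsilon$. Constants are now uniform along this sequence, and $\approx$ denotes equality up to an error tending to $0$ in norm.

Let $\E\subset\F^N$ consist of the tuples for which $e_i\mapsto h_i$ commutes with the orthogonal group $O(N)$. Trees belong to $\E$. Elements of $\E$ have only odd degrees. Put $\V=\E\oplus\K^N$. For $h\in\V$ and $A\in\E$ we have
\begin{equation}\label{schur}
\ip{h_i,A_j}=\delta_{ij}\ip{h,A}.
\end{equation}
For vectors and tuples put $\|x\|_w=\sum_n(n+1)^2\|P_nx\|$, using Hilbert norms on the right. By Corollary \ref{haag}(a) and \eqref{schur}, $K\|\cdot\|_w$ dominates the operator norm of a vector, or of each entry of a tuple in $\E$.

\begin{lemma}\label{trilinear}
Fix two arguments of $\mu$ to be homogeneous unit vectors in $\E$, of degrees $a$ and $b$. In the remaining argument, $\mu$ is a sum of at most $(a+1)^2(b+1)^2$ operators on $\V$, given by the terms of \eqref{four}. Each shifts the degree by a fixed amount of at most $a+b$ and has norm at most $K$. The terms with $mk=0$ have norm at most $K/|c|$. Consequently $\mu$ is uniformly bounded on $\E$ for $\|\cdot\|_w$.
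\end{lemma}

\begin{proof}
We estimate the terms of $\frac1{qN^2}\sum_{i,j}\tau(A_jB_iC_jD_i)$ for homogeneous unit tuples. If $mk\ge1$, use Lemma \ref{term}(a). If $m=0$, use Lemma \ref{term}(b): one of $A,C$ lies in $\E$, so $\|\sum_jA_j\otimes C_j\|_2=\sqrt N$. The case $k=0$ is symmetric, except when $B,D\in\K^N$, and then terms with $k=0$ vanish. For the last assertion, fix the two arguments of smallest degree.
\end{proof}

By Lemma \ref{term}(a), the maps $(x,h)\mapsto(xh_i)_i$ and $(h,h')\mapsto\frac1N\sum_jh_jh'_j$ satisfy the same kind of bounds.

In the next two lemmas $c$ is bounded, so $q=O(N^{-1/2})$. By (F3), a bounded number of letters at the ends of a word may then be treated as ordinary tensor factors, at the cost of factors $1+O(q)$. For trees $A,B$ define
\begin{gather*}
R_Ax=(x\circ A_i)_i,\qquad L_Ax=(A_i\circ x)_i,\\
S^R_{A,B}h=[h,A,B],\qquad S^0_{A,B}h=[A,h,B],\qquad S^L_{A,B}h=[A,B,h].
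\end{gather*}
Each identity below has a mirror image, obtained by reversing words, which we use without comment.

\begin{lemma}\label{overlap}
For fixed trees, $R_{A'}^*R_A\approx\delta_{AA'}$. On $\V$, for $a\in\{L,0,R\}$,
\begin{gather*}
(S^a_{A',B'})^*S^a_{A,B}\approx\delta_{AA'}\delta_{BB'},\qquad R_X^*S^a_{A,B}\approx0,\\
(S^0_{A',B'})^*S^R_{A,B}\approx\delta_{BB'}R_AL_{A'}^*,\qquad(S^L_{A',B'})^*S^R_{A,B}h\approx\delta_{AB'}\ip{h,A'}B .
\end{gather*}
\end{lemma}

\begin{proof}
On ordinary tensors, each operator is an isometry which permutes legs and inserts copies of $N^{-1/2}\sum e_j\otimes e_j$ at certain pairs of points. The projections onto this vector at two pairs with exactly one common point have a product of norm $1/N$. So in a fixed degree we need only consider the case in which the pairs inserted by the two operators together form a partial matching.

Suppose an interval $I$ carries a tree whose root is paired with $0$, and an interval $J$ carries any tree. Then
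\begin{equation}\label{nested}
J\subset I,\quad\text{or}\quad J\cap I=\emptyset,\quad\text{or}\quad J\text{ extends beyond $I$ on both sides.}
\end{equation}
Indeed, if a boundary gap of $I$ is interior to $J$, then by (T1) a chord of $J$ spans it, and that chord cannot end in $I$. This gives the formula for $R_{A'}^*R_A$. In the other cases we name the intervals after what they carry. Recall that elements of $\V$ have positive degree.

\emph{The case $hAB=h'A'B'$.} The trees $A$ and $A'$ have the same root. By \eqref{nested}, $B$ misses $A'$ and $B'$ misses $A$. So $B=B'$, and then $A=A'$.

\emph{The case $AhB=A'h'B'$.} By (T1), both $A\cup B$ and $A'\cup B'$ are the component of the first letter in the crossing graph of the matching. Hence $A=A'$ and $B=B'$.

\emph{The case $hAB=A'h'B'$.} Neither $A'$ nor $B'$ contains the root of $A$. So $A'$ lies to its left, and $B'\subset B$ by \eqref{nested}. The only pair leaving $B'$ ends in $A'$, so $B'=B$ by (T1). That pair also shows $A'\not\subset A$. Thus $A'$ is an initial part of $h$, and the contraction is $R_AL_{A'}^*$.

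\emph{The case $hAB=A'B'h'$.} The trees $A$ and $B'$ have the same root. By \eqref{nested}, $A'$ misses $A$ and $B$ misses $B'$. So neither of $A,B'$ extends beyond the other on both sides, and $A=B'$. The contraction is $(\sum_j\ip{h_j,A_i'}B_j)_i$, and \eqref{schur} applies.

Finally, $R_X$ pairs the last letter with $0$, which is incompatible with each $S^a_{A,B}$.
\end{proof}

The series $G=\sum_nT_nc^{-2n}$ converges and satisfies $G=1+G^3/c^2$. It would equal $3/2$ at $c^2=27/4$. Hence
\begin{equation}\label{sigma}
\sigma^2:=3G^2/c^2=3(1-1/G)
\end{equation}
stays in a compact subset of $(0,1)$. Put
\[
Y=\sum_{n(A)\le n_0}c^{-n(A)}A,
\]
a self-adjoint element of $\E$. We let $n_0\to\infty$ along the sequence so slowly that the errors for fixed trees, in Lemma \ref{overlap} and in the next proof, still tend to $0$ when summed over all trees with at most $3n_0+1$ brackets. Extend $R_A$, $L_A$ and $S^a_{A,B}$ linearly in the trees, and omit the subscripts when they equal $Y$. Then
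\begin{equation}\label{rec}
\|Y\|^2\approx G,\qquad Y\approx X+c^{-1}S^0Y,\qquad R\approx R_X+c^{-1}S^RR .
\end{equation}

\begin{lemma}\label{products}
As operators in $h\in\V$,
\begin{align*}
c\,\mu(h,Y,Y)&\approx(S^R+S^{R*})h+cR_XR_X^*h+\tfrac{2G}cRR^*h,\\
c\,\mu(Y,h,Y)&\approx(S^0+S^{0*})h+c\ip{h,X}X+\tfrac{2G}c\ip{h,Y}Y,
\end{align*}
and $\frac1N\sum_jh_jY_j\approx R^*h$. Moreover, $\Phi\approx G\tau(\cdot)1$ on $\F\oplus\K$.
\end{lemma}

\begin{proof}
Replace the two copies of $Y$ by fixed trees. A term of \eqref{four} splits each tree into three parts, which we denote by superscripts. Colour a point \emph{in} if it is contracted with $h$, \emph{out} if it appears in the result, and \emph{glued} if it is contracted with the other tree. Writing $0_A$ for the point $0$ of a tree $A$, we have
\[
\begin{array}{c|ccc|c}
&\text{in}&\text{out}&\text{glued}&mk\\\hline
\mu(h,B,C)&0_C,B^1,C^2&0_B,B^2,C^3&B^3,C^1&|C^2||B^2|\\
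\mu(A,h,C)&A^3,C^1&A^1,C^3&0_A,0_C,A^2,C^2&|A^2|\,k
\end{array}
\]
In the second row $k$ counts the surviving letters of $h$, and terms with $A^2\neq\emptyset$ vanish on $\K^N$. Expand $\Delta$ on the trees, and the pairings that involve their letters, as sums of permutations. In the \emph{planar} summand the parts are consecutive intervals and nothing is permuted. Every other summand has an additional factor $q$.

In each summand, the pairs of the two trees join up into loops, paths whose ends have the same colour, and paths from in to out. These contribute $N$, $N^{1/2}$ and $1$, respectively, to the operator norm. The normalization in $c\mu$ is $N^{1/2}$ times a factor $N^{-1/2}$ for each pair. Let $\ell$ denote the number of pairs in a component, and put
\[
d=\sum_{\text{loops}}(\ell-2)+\sum_{\text{same colour}}(\ell-1)+\sum_{\text{in to out}}\ell .
\]
All contributions to $d$ are nonnegative, and the summand has norm $O(N^{(1-d-mk)/2})$.

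If $d=0$, no pair joins different colours. In the first row, the partners of $0_B$ and $0_C$ then lie in $B^2$ and $C^2$. In the second row, $A^2\ne\emptyset$ and an even number of letters of $h$ are contracted, so $k\ge1$ on $\E$. Thus $d+mk\ge1$ always. Only the planar summands with $d+mk=1$ survive. By (T1), a part is empty if it contains all the points of its colour in its tree and meets no pair of mixed colour.

Consider the first row.
\begin{itemize}
\item If $d=0$, then $B=B^2$ and $C=C^2$, so $B=C=X$. This gives $cR_XR_X^*$.
\item Suppose the only mixed pair goes from in to out. If it lies in $C$, then $B=B^2$, so $C^2=\emptyset$ and $C=C^3$. This gives $S^R_{B,C}$. If it lies in $B$, we get $(S^R_{C^*,B^*})^*$ in the same way.
\item Suppose there is one path of length two with both ends out. Then $B^1=\emptyset$ and the root of $C$ lies in $C^2$. Hence $B^2=\emptyset$ and $B=B^3$. By (T2), $C=[C^1,C^2,C^3]$. All loops have length two, so $C^1=B^*$. This gives $R_{C^3}R_{(C^2)^*}^*$. With both ends in, we get the adjoints of such operators.
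\end{itemize}
After summing over trees, each of the last two families contributes $\frac GcRR^*$.

Consider the second row.
\begin{itemize}
\item If $d=0$, then $A=A^2=C^*$, and the operator multiplies degree $k$ by $\sqrt Nq^{mk}$. It survives for $A=C=X$ and $k=1$, and gives $c\ip{h,X}X$.
\item If there is one path of length two with ends of the same colour, an even number of letters of $h$ are contracted. So $k\ge1$ and $m=0$. This gives $S^0_{A,C}$ or $(S^0_{A^*,C^*})^*$.
\item Suppose the only mixed pair goes from in to out and lies in $A$. Then $C=C^2$ and $k=0$. By (T2), $A=[A^1,A^2,A^3]$, and $A^2=C^*$. By \eqref{schur} this gives $\ip{h,(A^3)^*}A^1$, which sums to $\frac Gc\ip{h,Y}Y$. The mirror case contributes the same.
\end{itemize}

The operator $\Phi$ has the summands of the second row with a further factor $N^{-1/2}$. Only the planar ones with $d=k=0$ survive, and they give $G\tau$. Finally, a summand of $\frac1N\sum_jh_jA_j$ has norm $O(N^{-d/2})$, where $d$ counts the pairs from in to out and $0_A$ is in. By (T1), only the full contraction $R_{A^*}^*h$ survives.
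\end{proof}

\begin{prop}\label{approx}
Suppose that $c$ is bounded or that $|c|\to\infty$. There are self-adjoint polynomial tuples $Y\in\E$, numbers $G,\lambda\in[1,2]$, and constants $\gamma>0$, $\theta<1$ and $K$, such that eventually:
\begin{enumerate}
\item[(a)] $\|P_nY\|\le K\theta^n$, $\ \mu(Y,Y,Y)\approx\lambda Y$ and $\Phi1\approx G$ in $L^2$;
\item[(b)] $\|\Phi\|\le\rho G+o(1)$ on $(\F\ominus\mathbb C)\oplus\K$;
\item[(c)] $\ip{Hh,h}\le-\gamma\|h\|^2+K\nu(h)$ on $\V$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c$ be bounded. Take $Y$ and $G$ as above and $\lambda=1+\sigma^2$. We have $\|P_{2n+1}Y\|\le2T_n^{1/2}|c|^{-n}$, which decays exponentially. By \eqref{rec} and Lemma \ref{overlap}, $S^0Y\approx c(Y-X)$ and $S^{0*}Y\approx G^2c^{-1}Y$. Lemma \ref{products} now gives (a) and (b).

For (c), we compute quadratic expressions modulo $K\|h\|\nu(h)^{1/2}+o(1)\|h\|^2$. By Lemma \ref{products} we may then discard $R^*h$, $L^*h$ and $\ip{h,Y}=\tau(R^*h)$. Let $S=S^L+S^0+S^R$ and $z=h-c^{-1}Sh$. By Lemma \ref{overlap}, $S^{a*}Sh$ may be replaced by $G^2h$ for each $a$. Thus $\|c^{-1}Sh\|^2=\sigma^2\|h\|^2$, and $\|z\|^2\ge(1-\sigma)^2\|h\|^2$. Also $R_X^*S\approx0$, $L_X^*S\approx0$ and $\ip{Sh,X}=0$. Lemma \ref{products} therefore gives
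\[
\ip{Hh,h}=-\|z\|^2+\|R_X^*z\|^2+\|L_X^*z\|^2+|\ip{z,X}|^2 .
\]
By \eqref{rec}, $R^*Sh\approx c^{-1}R^*S^{R*}Sh$, so $R^*z$, $L^*z$ and $\ip{z,Y}$ may be discarded too. We may then replace $X$ by $X-Y/G$ in the last three terms. By \eqref{sigma}, $\|X-Y/G\|^2\approx1-1/G=\sigma^2/3$. Hence, modulo the stated errors,
\[
\ip{Hh,h}\le-(1-\sigma^2)\|z\|^2\le-(1-\sigma^2)(1-\sigma)^2\|h\|^2,
\]
and (c) follows.

If $|c|\to\infty$, take $Y=X$ and $G=\lambda=1$. By Lemma \ref{trilinear}, only terms with $mk\ge1$ matter. So up to $o(1)$, the operator $\mu(X,\cdot,X)$ is $q^{n-1}$ on the part of $\E$ of degree $n$ and is $0$ on $\K^N$. Likewise $\mu(\cdot,X,X)\approx R_XR_X^*$ and $\mu(X,X,\cdot)\approx L_XL_X^*$. By (F1), $\frac1N\sum_jh_jX_j\approx R_X^*h$. The part of $\E$ of degree one is $\mathbb CX$, and $|\ip{h,X}|^2\le\nu(h)$. Hence
\[
\ip{Hh,h}\le-(1-\rho^2-o(1))\|h\|^2+2\nu(h).
\]
By Lemma \ref{term}(b), $\Phi$ equals $\sum_nq^nP_n$ on $\F$ and $0$ on $\K$, up to $O(N^{-1/2})$. This proves all three assertions.
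\end{proof}

\subsection{The exact relations}

\begin{prop}\label{exact}
In the setting of Proposition \ref{approx}, the hypotheses of Proposition \ref{rigid} are eventually satisfied.
\end{prop}

\begin{proof}
Let $Y,G,\lambda$ be as in Proposition \ref{approx}. Let $\E_{sa}$ be the self-adjoint part of $\E$, and let $\mathcal I$ be the space of $O(N)$-invariant vectors in $\F$ with real trace. Both are graded real Hilbert spaces. Define $J\colon\mathcal I\to\E_{sa}$ by $(J\Lambda)_i=\Lambda Y_i+Y_i\Lambda^*$. Then $J^*h=\frac2N\sum_jh_jY_j$ and $\nu(h)=\frac12\|J^*h\|^2$. With $Y'=Y+h$, put
\[
\mathcal G(h,\Lambda)=\Big(\mu(Y',Y',Y')-\lambda Y'+\Lambda Y'+Y'\Lambda^*,\ \ \Phi1-G+J^*h+\frac1N\sum_jh_j^2\Big).
\]
By Lemma \ref{trilinear}, this is a cubic map of $\E_{sa}\oplus\mathcal I$ whose coefficients are uniformly bounded for $\|\cdot\|_w$. The vector $\mathcal G(0)$ tends to $0$ in $L^2$, and its components decay exponentially at a uniform rate. So $\|\mathcal G(0)\|_w\to0$. The derivative at $0$ is
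\[
\mathcal M=\begin{pmatrix}H&J\\J^*&0\end{pmatrix}.
\]

We first invert $\mathcal M$ in $L^2$. We have $\frac1N\sum_i(J\Lambda)_iY_i=\Lambda\,\Phi1+\Phi\Lambda^*$. Since $\tau(\Lambda)$ is real and $\|\Phi1-G\|\to0$, Proposition \ref{approx}(b) shows that $J$ is uniformly bounded below. Let $s=\|\mathcal M(h,\Lambda)\|$. Then $\|\Lambda\|_2\le K(s+\|h\|)$. By Proposition \ref{approx}(c) and the identity $\ip{Hh,h}=\ip{Hh+J\Lambda,h}-\ip{\Lambda,J^*h}$,
\[
\gamma\|h\|^2\le s\|h\|+s\|\Lambda\|_2+Ks^2 .
\]
Hence $\|h\|+\|\Lambda\|_2\le Ks$. Since $\mathcal M$ is self-adjoint, it is invertible and $\|\mathcal M^{-1}\|\le K$.

Next we use the Combes--Thomas argument \cite{CT}. By Lemma \ref{trilinear} and the decay of $Y$, we have $\|P_m\mathcal MP_n\|\le K\theta_1^{|m-n|}$ for some $\theta_1<1$. If $f$ is bounded and $1$-Lipschitz, conjugation by $\sum_ne^{\delta f(n)}P_n$ changes $\mathcal M$ by $O(\delta)$ in norm. For a small fixed $\delta>0$ the conjugated operators thus have uniformly bounded inverses. This gives $\|P_m\mathcal M^{-1}P_n\|\le Ke^{-\delta|m-n|}$, so $\mathcal M^{-1}$ is uniformly bounded for $\|\cdot\|_w$.

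The map $x\mapsto x-\mathcal M^{-1}\mathcal G(x)$ is therefore eventually a contraction of a $\|\cdot\|_w$-ball whose radius tends to $0$. At its fixed point, $\mathcal G(h,\Lambda)=0$. The self-adjoint part of the second component reads $\frac1N\sum_jY_j'^2=G$. Thus $Y'$ and $\Lambda$ satisfy (a) of Proposition \ref{rigid}. By Lemma \ref{trilinear}, replacing $Y$ by $Y'$ changes $\Phi$, $H$ and the quadratic form $\nu$ by $o(1)$ in norm. Since $\|\Lambda\|\to0$, conditions (b) and (c) hold as well, with $\gamma/2$ in place of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
If the statement about von Neumann algebras were false, there would be a sequence $(N,q)$ as above along which $\Gamma_q(\R^N)$ is a free group factor. On a subsequence, either $c$ is bounded or $|c|\to\infty$. Propositions \ref{exact} and \ref{rigid} then give a contradiction. Finally, $\A_0(\R^N)$ has a unique tracial state for $N\ge2$; see for instance \cite{AJW}. An isomorphism $\A_q(\R^N)\cong\A_0(\R^N)$ would therefore preserve the traces and extend to the von Neumann algebras.
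\end{proof}

\end{document}
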